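\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,enumitem}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=2.5cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\deln}{\partial_{\mathbf n}}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}

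\begin{document}

\title[Failure of strict separation in three dimensions]
{Failure of the strict separation property for a three-dimensional bulk-surface Cahn--Hilliard model with non-degenerate mobility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35K35, 35K59, 35B44, 35C06, 35B65}
\keywords{Cahn--Hilliard equation, Flory--Huggins potential, strict separation, non-degenerate mobility, dynamic boundary conditions, self-similar solutions.}

\begin{abstract}
In two dimensions, solutions of the Cahn--Hilliard equation with the Flory--Huggins potential and a smooth non-degenerate mobility stay uniformly away from the pure phases after any positive time. We show that this is false in three dimensions. We construct a smooth, strictly positive mobility for which, in every smooth bounded domain, some smooth and strictly separated initial datum of arbitrarily small $H^1$-norm generates a solution whose maximum tends to $1$ in finite time. All weak solutions with this datum coincide up to that time. The result covers homogeneous Neumann boundary conditions and the bulk-surface model with arbitrary coupling parameters. The same mobility works for potentials with power-type singularities, including those for which separation is known when the mobility is constant. The main ingredient is a bounded, non-radial, backward self-similar solution of $\partial_tu+\Div(m(u)\nabla\Delta u)=0$.
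\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\R^3$ be a bounded domain with smooth boundary $\Ga$ and outer unit normal $\mathbf n$. We consider the bulk-surface Cahn--Hilliard system
\begin{subequations}\label{SYS}
\begin{align}
&\partial_t\phi=\Div(m(\phi)\nabla\mu),\qquad \mu=-\Delta\phi+F'(\phi)&&\text{in }\Om\times(0,\infty),\\
&\partial_t\psi=\Delta_\Ga\theta-\beta m(\phi)\deln\mu,\qquad\theta=-\Delta_\Ga\psi+G'(\psi)+\alpha\deln\phi&&\text{on }\Ga\times(0,\infty),\\
&K\deln\phi=\alpha\psi-\phi,\qquad Lm(\phi)\deln\mu=\beta\theta-\mu&&\text{on }\Ga\times(0,\infty),\label{SYS:BC}\\
&(\phi,\psi)|_{t=0}=(\phi_0,\psi_0).
\end{align}
\end{subequations}
The unknowns are the phase-fields $\phi,\psi$ and the chemical potentials $\mu,\theta$. The function $m$ is the bulk mobility, and the surface mobility has been set to one. We allow $\alpha,\beta\in\R$ and $K,L\in[0,\infty]$. For $K=\infty$ or $L=\infty$, the corresponding condition in \eqref{SYS:BC} means that the normal derivative vanishes. Thus the choice $K=L=\infty$ contains the classical Cahn--Hilliard equation with Neumann boundary conditions. We refer to \cite{KS,Stange} for the background of the model.

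The main example for $F$ and $G$ is the Flory--Huggins potential
\[
W_{\log}(s)=\frac\Theta2\big[(1+s)\ln(1+s)+(1-s)\ln(1-s)\big]-\frac{\Theta_0}2s^2,\qquad 0<\Theta<\Theta_0 .
\]
With $\chi(K)=1/K$ for $K\in(0,\infty)$ and $\chi(0)=\chi(\infty)=0$, the system dissipates the energy
\[
E(\phi,\psi)=\int_\Om\frac12|\nabla\phi|^2+F(\phi)\dd x+\int_\Ga\frac12|\nabla_\Ga\psi|^2+G(\psi)+\frac{\chi(K)}2|\alpha\psi-\phi|^2\dd\Ga .
\]
A solution has the \emph{instantaneous strict separation property} if for every $\tau>0$ there is $\delta>0$ with
\begin{equation}\label{SEP}
\norm{\phi(t)}_{L^\infty(\Om)}\le1-\delta,\qquad\norm{\psi(t)}_{L^\infty(\Ga)}\le1-\delta\qquad\text{for all }t\ge\tau .
\end{equation}
This property allows one to treat the singular potential as a smooth function. It is the usual starting point for higher regularity and for the \L ojasiewicz--Simon method.

\medskip\noindent
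\textbf{Goals and novelties of this paper.}
In two dimensions and for constant mobility, strict separation for $W_{\log}$ goes back to Miranville and Zelik \cite{MZ}. See \cite{GGM,GGG,GP} for other proofs and weaker assumptions, and \cite{FW,LW,KS} for dynamic boundary conditions. Conti, Galimberti, Gatti and Giorgini \cite{CGGG} extended it to non-degenerate mobilities, and Stange \cite[Theorem~3.7]{Stange} did so for the bulk-surface model.

In three dimensions and for constant mobility, separation holds for large times \cite{AW,FW,LW}. It holds instantaneously if $F'$ has a sufficiently strong power-type singularity \cite{MZ,LP}. For non-degenerate mobility, the available results include global weak solutions \cite{BB,KS}, their convergence to equilibrium \cite{GrP}, and strong solutions for short times or near energy minimizers \cite{CGGS}. Instantaneous separation for $W_{\log}$ in three dimensions has been proved for the nonlocal equation \cite{Po}, and for a relaxed equation with non-degenerate mobility \cite{CGGGR}. It is therefore natural to ask whether the separation theorems of \cite{CGGG,Stange} extend to three dimensions.

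We prove that they do not. For a suitable smooth and strictly positive mobility, a solution of \eqref{SYS} with smooth, strictly separated data loses separation in finite time (Theorem~\ref{THM}). There is no forcing, and the loss occurs in the interior of an arbitrary smooth domain. No power-type singularity of the potential prevents it, so the three-dimensional results of \cite{MZ,LP} do not extend to non-degenerate mobilities either. Our mobility is specially constructed and the ratio $\max m/\min m$ is very large. The case of $W_{\log}$ with constant mobility is not decided here.

The mechanism is the self-similar collapse of a cluster of small droplets. The mobility equals one except on two short intervals, where it is very small. The corresponding level sets of $\phi$ act as weakly permeable membranes around the droplets. A single droplet cannot collapse self-similarly in this regime, because it shifts the surrounding concentration by a fixed amount on every dyadic scale. We cancel this shift by placing a ring of droplets of the opposite sign around a central one. This gives an exact self-similar solution of the equation without potential (Theorem~\ref{THM:PROFILE}), which we normalize to have maximum $1$. The potential is of lower order under scaling, but it is singular at the maximum of the profile. We control its effect by monotonicity.

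Several ideas come from other problems. Coefficients designed to admit a self-similar singularity are familiar from parabolic systems \cite{SJ,Mo}. The replacement of point charges by small patches is modelled on the desingularization of point vortices \cite{Tu}. A central bubble surrounded by a ring of opposite bubbles appears in the sign-changing solutions of the Yamabe equation in \cite{dPMPP}. The removal of finitely many unstable modes and the inner--outer decomposition are standard in blow-up constructions, see \cite{MeZa,CdPM}.

\medskip\noindent
\textbf{Structure of this paper.}
Section~\ref{S:PRE} contains notation, tools and assumptions, and Section~\ref{S:MAIN} states the results. The self-similar profile is constructed in Section~\ref{S:PROFILE}. Three auxiliary evolution problems are studied in Section~\ref{S:AUX} and combined in Section~\ref{S:PROOF}. Appendix~\ref{S:APP} proves weak-strong uniqueness.

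\section{Functional framework, assumptions and preliminaries}\label{S:PRE}

\subsection{Notation and function spaces}
We write $\LL^q=L^q(\Om)\times L^q(\Ga)$ and $\HH^j=H^j(\Om)\times H^j(\Ga)$. Pairs are denoted by bold letters, for instance $\bm\phi=(\phi,\psi)$ and $\bm\mu=(\mu,\theta)$, and $(\cdot,\cdot)$ is the inner product of $\LL^2$. Let $\HH^1_K=\HH^1$ if $K>0$, and $\HH^1_K=\{\bm\phi\in\HH^1:\phi=\alpha\psi\text{ on }\Ga\}$ if $K=0$. For $\bm\zeta=(\zeta,\xi)$ we set
\[
(\bm\phi,\bm\zeta)_K=\int_\Om\nabla\phi\cdot\nabla\zeta\dd x+\int_\Ga\nabla_\Ga\psi\cdot\nabla_\Ga\xi+\chi(K)(\alpha\psi-\phi)(\alpha\xi-\zeta)\dd\Ga .
\]
The space $\HH^1_L$ and the form $(\cdot,\cdot)_L$ are defined with $(L,\beta)$ in place of $(K,\alpha)$. The form $(\cdot,\cdot)_{L,[\phi]}$ has the additional weight $m(\phi)$ in the bulk integral.

Balls in $\R^3$ are denoted by $B_r(y)$, with $B_r=B_r(0)$. We put $\Lambda=y\cdot\nabla$ and $\dot H^1=\{u\in L^6(\R^3):\nabla u\in L^2\}$. The Newton potential of $g$ is $(-\Delta)^{-1}g$, and $\hat g(\xi)=\int e^{-i\xi\cdot y}g\dd y$. The kernel of $e^{-t\Delta^2}$ on $\R^3$ is $\KK_t=t^{-3/4}\KK_1(t^{-1/4}\,\cdot)$, where $\hat\KK_1=e^{-|\xi|^4}$. For a cut-off function $\zeta$, the commutator $[\Delta^2,\zeta]$ is a third-order operator with coefficients supported in $\supp\nabla\zeta$. All cut-off functions take values in $[0,1]$.

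\subsection{Important tools}
Besides the Schauder--Tychonoff theorem and classical elliptic theory, we use the following facts.
\begin{enumerate}[label=\textbf{(T\arabic*)},leftmargin=*]
\item\label{T1} If $\mathbf u\in\HH^1_K$ and $\mathbf f\in\LL^2$ satisfy $(\mathbf u,\bm\zeta)_K=(\mathbf f,\bm\zeta)$ for all $\bm\zeta\in\HH^1_K$, then $\norm{\mathbf u}_{\HH^2}\le C(\norm{\mathbf f}_{\LL^2}+\norm{\mathbf u}_{\HH^1})$. The same holds for $L$. See \cite[Theorem~3.3]{KL} and \cite[Proposition~4.2]{Stange}.
\item\label{T2} Let $a$ be smooth and bounded below by a positive constant. On $\R^3$ and a bounded time interval, an operator $\partial_t+a\Delta^2+(\text{lower order})$, whose coefficients are bounded with all derivatives, is an isomorphism from the functions in $L^2(H^4)\cap H^1(L^2)$ with zero initial value onto $L^2(L^2)$. The corresponding interior $L^q$ and Schauder estimates hold as well. See \cite{So}.
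\item\label{T3} Let $a>0$ and $P$ be smooth. A solution of $\partial_tu+\Div(a(u)\nabla\Delta u)=\Delta P(u)$ that is locally in $L^2(H^4)\cap H^1(L^2)$ is smooth. This holds up to the initial time wherever the datum is smooth. If $a=1$, it suffices that $u$ is a bounded distributional solution, and the local bounds depend only on $\sup|u|$ and on bounds for the derivatives of $P$ and of the datum.
\end{enumerate}
Statement \ref{T3} follows from \ref{T2} by bootstrapping. For the first part, note that $u$ is H\"older continuous, and that $u\in W^{4,1}_q$ with $2\le q<7/3$ gives $|\nabla u||D^3u|\in L^{\tilde q}$ locally, where $1/\tilde q=2/q-4/7<1/q$.

\subsection{Main assumptions}
\begin{enumerate}[label=\textbf{(A\arabic*)},leftmargin=*]
\item\label{A1} $\Om\subset\R^3$ is a bounded domain of class $C^\infty$, $K,L\in[0,\infty]$, and $\alpha,\beta\in\R$.
\item\label{A2} $F,G\in C^\infty(-1,1)$ satisfy $F'(0)=G'(0)=0$. There are $C_0>0$ and $p\ge1$ such that $F'',G''\ge-C_0$ on $(-1,1)$ and $F'(s)\le C_0(1-s)^{-p}$ for $s\in[0,1)$.
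\end{enumerate}
Assumption \ref{A2} holds for $W_{\log}$ at all temperatures, and for $F'(s)=s(1-s^2)^{-p}-\Theta_0s$.

\section{Main results}\label{S:MAIN}

\subsection{Loss of strict separation}
Weak solutions are understood as in \cite[Definition~3.1]{Stange}.

\begin{definition}
A \emph{weak solution} of \eqref{SYS} on $[0,T]$ is a pair
\[
\bm\phi\in C([0,T];\LL^2)\cap H^1(0,T;(\HH^1_L)')\cap L^\infty(0,T;\HH^1_K),\qquad\bm\mu\in L^2(0,T;\HH^1_L)
\]
with $\bm\phi(0)=(\phi_0,\psi_0)$, $|\phi|,|\psi|<1$ a.e., and $\mathbf W'(\bm\phi):=(F'(\phi),G'(\psi))\in L^2(0,T;\LL^2)$, such that
\begin{equation}\label{WF}
\langle\partial_t\bm\phi,\bm\zeta\rangle=-(\bm\mu,\bm\zeta)_{L,[\phi]},\qquad(\bm\mu,\bm\eta)=(\bm\phi,\bm\eta)_K+(\mathbf W'(\bm\phi),\bm\eta)
\end{equation}
a.e. in time for all $\bm\zeta\in\HH^1_L$ and $\bm\eta\in\HH^1_K$, and
\begin{equation}\label{EI}
E(\bm\phi(t))+\int_0^t(\bm\mu,\bm\mu)_{L,[\phi]}\dd\tau\le E(\bm\phi(0))\qquad\text{for all }t\in[0,T].
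\end{equation}
A \emph{separated strong solution} on $[0,T]$ is a solution of \eqref{WF} with the given initial datum, with $\sup|\phi|<1$ and $\sup|\psi|<1$, and with
\[
\bm\phi\in H^1(0,T;\HH^1_K)\cap L^\infty(0,T;\HH^2),\qquad\bm\mu\in L^2(0,T;\HH^2\cap\HH^1_L).
\]
\end{definition}

Testing \eqref{WF} with $\bm\mu$ and $\partial_t\bm\phi$ shows that a separated strong solution satisfies \eqref{EI} with equality.

\begin{theorem}\label{THM}
There exists $m\in C^\infty([-1,1])$ with $0<m\le1$ on $[-1,1]$ that has the following property. Assume \ref{A1} and \ref{A2}, and let $\eps_*>0$. Then there are $T\in(0,\eps_*)$ and an initial datum
\[
\phi_0\in C_c^\infty(\Om),\qquad\psi_0=0,\qquad\norm{\phi_0}_{L^\infty(\Om)}<1,\qquad\norm{\phi_0}_{H^1(\Om)}<\eps_*,
\]
such that the following statements hold.
\begin{enumerate}[label=\textbf{(\Roman*)},leftmargin=*]
\item \textbf{Loss of separation.} System \eqref{SYS} has a solution on $[0,T)$ that is a separated strong solution on $[0,T']$ for every $T'<T$. It satisfies $\phi\in C^\infty(\Om\times[0,T))$ and
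\[
\lim_{t\nearrow T}\ \max_{\overline\Om}\phi(\cdot,t)=1 .
\]
\item \textbf{Uniqueness.} Every weak solution on $[0,T]$ with this datum coincides with this solution on $[0,T)$. In particular, no global weak solution with this datum satisfies \eqref{SEP} for any $\tau\in(0,T)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Global weak solutions exist, for example, if $F=G=W_{\log}$, $|\alpha|\le1$ and $\alpha\beta|\Om|+|\Ga|\ne0$, see \cite[Theorem~3.4]{KS}. In our construction, the maximum of $\phi(\cdot,t)$ is attained in the interior. At such a point $\mu\ge F'(\phi)$, so for a singular potential the chemical potential becomes unbounded as $t\nearrow T$. The theorem concerns this limit. It does not assert that $\phi(\cdot,T)$ takes the value $1$, or that the behavior is stable under perturbations of the datum.
\end{remark}

\subsection{A backward self-similar solution}
The mobility in Theorem~\ref{THM} is provided by the next result.

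\begin{theorem}\label{THM:PROFILE}
There exist $m\in C^\infty(\R)$ and $U\in C^\infty(\R^3)$ such that
\begin{equation}\label{PROFILE}
\tfrac14\Lambda U+\Div(m(U)\nabla\Delta U)=0\qquad\text{in }\R^3
\end{equation}
and, for some positive constants $m_*,c_0,C_j$,
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*]
\item $m_*\le m\le1$, and $m=1$ on $[-\frac14,\frac14]\cup[\frac34,\infty)$;
\item $U(0)=1$, and $-\frac35\le U(y)\le1-c_0|y|^2$ for $|y|\le1$;
\item $|U(y)|\le\frac18$ for $|y|\ge\frac12$, and $|D^jU(y)|\le C_j(1+|y|)^{-j}$ on $\R^3$ for all $j\ge1$.
\end{enumerate}
\end{theorem}

Equation \eqref{PROFILE} says that $U(x/(-t)^{1/4})$ solves $\partial_tu+\Div(m(u)\nabla\Delta u)=0$ for $t<0$.

\section{The self-similar profile}\label{S:PROFILE}

We look for $U$ such that $-\Delta U$ is close to a sum of point charges. We first study the linear equation that holds away from the charges.

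\subsection{The equation with constant mobility}
For $\varphi\in L^6(\R^3)$, define
\[
d(\varphi)=-\int_{\R^3}\varphi\,\Delta\KK_1\dd y,\qquad
\mathcal T\varphi(y)=-\int_0^1\Big[(\Delta\KK_{1-\sigma}*\varphi)(\sigma^{1/4}y)+d(\varphi)\Big]\frac{\mathrm d\sigma}\sigma .
\]
For a finite measure $g$ supported in $B_1$, we define $d(g)$ in the same way and put
\[
\mathcal Rg(y)=\frac1{(2\pi)^3}\int_{\Sp}\int_0^\infty\int_0^s i\omega\,e^{i\varrho y\cdot\omega}e^{\varrho^4-s^4}\,\partial_s\big(s\hat g(s\omega)\big)\dd\varrho\dd s\dd\omega .
\]
Since $s^4-\varrho^4\ge s^3(s-\varrho)$, we have
\begin{equation}\label{R:EST}
\norm{\mathcal Rg}_{L^\infty}\le\frac1{(2\pi)^3}\int_{\Sp}\int_0^\infty\big|\partial_s(s\hat g(s\omega))\big|\min\{s,s^{-3}\}\dd s\dd\omega .
\end{equation}
Moreover, $|\partial_s(s\hat g(s\omega))|\le(1+s)|g|(\R^3)$. By dominated convergence, $\mathcal Rg$ is continuous, and weak-$*$ convergence of measures supported in $B_{1/2}$ implies uniform convergence of $\mathcal Rg$.

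\begin{lemma}\label{L:T}
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=*]
\item The operator $\mathcal T:L^6(\R^3)\to W^{2,6}_{\rm loc}(\R^3)$ is continuous, $\norm{\nabla\mathcal T\varphi}_{L^\infty}\le C\norm\varphi_{L^6}$, and
\[
(\Delta^2+\tfrac14\Lambda)\mathcal T\varphi=-\Delta\varphi-d(\varphi).
\]
\item Let $g,h\in L^6(\R^3)$ be such that $g$ and $\Delta h$ are supported in $B_{1/4}$ and $d(g+h)=0$. Then $|D^j\mathcal T(g+h)(y)|\le C(j)(\norm g_{L^1}+\norm h_{L^6})|y|^{-j}$ for $|y|\ge\frac12$ and $j\ge0$.
\item If $g\in L^6(\R^3)$ is supported in $B_1$, then $\nabla\mathcal Tg=\nabla(-\Delta)^{-1}g+\mathcal Rg$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Xi(\sigma,x)=-(\Delta\KK_{1-\sigma}*\varphi)(x)$, so that $\Xi(0,0)=d(\varphi)$.

(a) H\"older's inequality gives $|\Xi|\le C(1-\sigma)^{-5/8}\norm\varphi_{L^6}$ and $|\nabla\Xi|\le C(1-\sigma)^{-7/8}\norm\varphi_{L^6}$, and $\Xi$ is Lipschitz for $\sigma\le\frac12$. Hence the integral converges and the gradient bound holds. The equation follows by integrating
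\[
(\Delta_y^2+\tfrac14\Lambda)\big[\Xi(\sigma,\sigma^{1/4}y)\big]=\sigma\frac{\mathrm d}{\mathrm d\sigma}\big[\Xi(\sigma,\sigma^{1/4}y)\big]
\]
against $\mathrm d\sigma/\sigma$. Elliptic regularity then gives the $W^{2,6}_{\rm loc}$ bound.

(b) Take $\varphi=g+h$ with $\norm g_{L^1}+\norm h_{L^6}=1$. The distribution $\Delta\varphi$ has order two and is supported in $B_{1/4}$. So on $\{\sigma\le\frac12\}\cup\{|x|\ge\frac13\}$, the function $\Xi$ is smooth and decays rapidly in $x$ with all derivatives. This set contains $(\sigma,\sigma^{1/4}y)$ for $|y|\ge\frac12$. Put $\varrho=\sigma^{1/4}|y|$. Since $\Xi(0,0)=0$, the $j$-th derivatives of $\Xi(\sigma,\sigma^{1/4}y)$ in $y$ are bounded by $C|y|^{-j}\min\{\varrho,\varrho^{-1}\}$. Now use $\mathrm d\sigma/\sigma=4\dd\varrho/\varrho$.

(c) By density we may assume $g\in C_c^\infty(B_1)$. Fourier inversion with $\xi=s\omega$ and the substitution $\varrho=\sigma^{1/4}s$ give
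\[
\nabla\mathcal Tg(y)=\frac1{(2\pi)^3}\int_{\Sp}\int_0^\infty i\omega\,e^{i\varrho y\cdot\omega}\int_\varrho^\infty4s^3e^{\varrho^4-s^4}s\hat g(s\omega)\dd s\dd\varrho\dd\omega .
\]
We integrate by parts in $s$. The boundary term $\varrho\hat g(\varrho\omega)$ yields $\nabla(-\Delta)^{-1}g$, and the remaining term is $\mathcal Rg$.
\end{proof}

\subsection{A balanced configuration of charges}
Let
\[
\kappa(R)=\frac{\Delta\KK_1(Re_1)}{\Delta\KK_1(0)}=\frac{\int_0^\infty s^4e^{-s^4}\frac{\sin Rs}{Rs}\dd s}{\int_0^\infty s^4e^{-s^4}\dd s}.
\]
Given $N\ge2$, $R\in(0,\frac15]$ and $\vartheta\in\R$, we set $y_0=0$, $q_0=\kappa(R)+\vartheta$, and
\[
y_j=R\Big(\cos\tfrac{2\pi(j-1)}N,\ \sin\tfrac{2\pi(j-1)}N,\ 0\Big),\qquad q_j=-\frac1N\qquad(1\le j\le N).
\]
Let $g_*=4\pi\sum_{j=0}^Nq_j\delta_{y_j}$. Since $\Delta\KK_1(0)<0$, we have $d(g_*)=c_1\vartheta$ with a constant $c_1>0$. The radial field acting on the charge at $y_1$ is
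\[
\mathcal F_*(R,\vartheta)=\Big(\sum_{j\ne1}\nabla\frac{q_j}{|y-y_j|}+\mathcal Rg_*\Big)\Big|_{y=y_1}\cdot e_1=\frac{S_N-q_0}{R^2}+\mathcal Rg_*(y_1)\cdot e_1,
\]
where $S_N=\frac1{4N}\sum_{j=1}^{N-1}1/\sin(\pi j/N)$.

\begin{lemma}\label{L:BAL}
There are $N\ge2$, $R_1\in(0,\frac15)$ and $\vartheta_1\in(0,\frac14)$ such that
\[
\mathcal F_*(R_1,\vartheta)<0<\mathcal F_*(\tfrac15,\vartheta)\qquad\text{for }|\vartheta|\le\vartheta_1 .
\]
\end{lemma}

\begin{proof}
By continuity it suffices to consider $\vartheta=0$. For $t\in(0,1)$, Euler's integral gives
\[
\frac\pi{\sin\pi t}=\frac1t+\frac1{1-t}-b(t),\qquad b(t)=\int_0^1\frac{x^t+x^{1-t}}{1+x}\dd x .
\]
Here $b>0$, $b(0)=1$ and $|b'|\le1$. Consequently,
\[
4\pi S_N=2\sum_{j=1}^{N-1}\frac1j-\frac1N\sum_{j=1}^{N-1}b\Big(\frac jN\Big)=2\sum_{j=1}^{N-1}\frac1j-\int_0^1b\dd t+\epsilon_N,\qquad\frac1{2N}\le\epsilon_N\le\frac3{2N}.
\]
Thus $S_N\to\infty$ and $4\pi(S_{N+1}-S_N)\le3/N$. As $S_2=\frac18$, there is a largest $N$ with $S_N<1$, and we fix it. From $4\pi\le4\pi S_{N+1}\le2+2\ln N$ we get $N>190$. Therefore
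\begin{equation}\label{SN}
0<1-S_N<0.002 .
\end{equation}

The probability measure proportional to $s^4e^{-s^4}\mathrm ds$ on $(0,\infty)$ has fourth moment $\frac54$. Its second moment is the quotient of the values of the gamma function at $\frac74$ and $\frac54$, which is $1.0139\ldots$ Using $\frac{x^2}6-\frac{x^4}{120}\le1-\frac{\sin x}x\le\frac{x^2}6$, we find
\begin{equation}\label{KAPPA}
0\le1-\kappa(R)\le0.175R^2,\qquad1-\kappa(\tfrac15)>0.006 .
\end{equation}

Next, let $b_1(x)=1-e^{-ix}+ixe^{-ix}$. Then
\[
\frac1{4\pi}\partial_s(s\hat g_*(s\omega))=q_0-1+\frac1N\sum_{j=1}^Nb_1(s\,\omega\cdot y_j).
\]
We have $|b_1(x)|\le2|x|$, $|b_1(x)-2ix|\le\frac32x^2$ and $\sum_jy_j=0$. So the mean over $\Sp$ of the modulus of the right-hand side is at most $|q_0-1|+\min\{Rs,\frac12R^2s^2\}$. Splitting the integral in \eqref{R:EST} at $s=1$ and $s=1/R$, we obtain
\[
\norm{\mathcal Rg_*}_{L^\infty}\le\frac2\pi\Big(0.175+\frac98+\frac12\ln\frac1R\Big)R^2 .
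\]
It follows that $R^2\mathcal F_*(R,0)\to S_N-1<0$ as $R\to0$. For $R=\frac15$, the last bound is less than $0.06$, and \eqref{SN} and \eqref{KAPPA} give $R^2\mathcal F_*>-0.002+0.006-0.0024>0$.
\end{proof}

For the rest of this section, $R\in[R_1,\frac15]$ and $|\vartheta|\le\vartheta_1$, and $\eps>0$ is small. All constants, and all terms $o(1)$ as $\eps\to0$, are uniform in $R$, $\vartheta$ and the functions introduced below.

\subsection{Droplets and membranes}
The model droplet is
\[
u_*(z)=\tfrac12(3-|z|^2)\ \text{ for }|z|\le1,\qquad u_*(z)=|z|^{-1}\ \text{ for }|z|\ge1 .
\]
It satisfies $-\Delta u_*=3\cdot\mathbf 1_{\{u_*>1\}}$. Put $\eta=\eps^{30}$. Let $H$ be smooth, with $H=0$ on $(-\infty,-\eta]$, $H=1$ on $[\eta,\infty)$ and $0\le H'\le1/\eta$. Define
\[
\mathcal B=\big\{u\in W^{2,6}(B_2):\norm{u-u_*}_{W^{2,6}(B_2)}\le\eps^{1/7},\ \norm{u-1}_{L^2(\Sp)}\le\eps\big\}.
\]
Every $u\in\mathcal B$ is $O(\eps^{1/7})$-close to $u_*$ in $C^1(\overline{B_2})$. Hence the layer $\{|u-1|\le\eta\}$ lies in the shell $\{||z|-1|\le\eps^{1/8}\}$, on which $\partial_ru=-1+o(1)$. The layer has radial width $O(\eta)$, and it is bounded by two radial graphs that are $C^1$-close to $\Sp$. We extend $H(u-1)$ by zero and set $\mathcal N(u)=(-\Delta)^{-1}(3H(u-1))$.

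\begin{lemma}\label{L:DROP}
Let $\Pi_2$ be the orthogonal projection of $L^2(\Sp)$ onto the spherical harmonics of degree at least two. For $u\in\mathcal B$ we have $\norm{\Pi_2\mathcal N(u)}_{L^2(\Sp)}\le\frac45\eps$ and
\[
\norm{H(u-1)-\mathbf 1_{B_1}}_{L^6}+\norm{\mathcal N(u)-u_*}_{W^{2,6}(B_2)}+\norm{\mathcal N(u)-u_*}_{L^\infty(\R^3)}\le C\eps^{1/6}.
\]
\end{lemma}

\begin{proof}
We have $\{u>1\}=\{r\omega:r<1+\varrho(\omega)\}$ with $\varrho=(1+o(1))(u|_{\Sp}-1)$. Thus $H(u-1)$ and $\mathbf 1_{B_1}$ differ on a set of measure $O(\eps)$, and the displayed estimate follows from the Calder\'on--Zygmund and H\"older inequalities. For $\omega\in\Sp$,
\[
\mathcal N(u)(\omega)-1=\frac3{4\pi}\int_{\Sp}\int_1^{1+\varrho(\omega')}\frac{r^2\dd r}{|\omega-r\omega'|}\dd\omega'+O(\eta^{1/6}).
\]
Since $|\omega-r\omega'|\ge\sqrt r\,|\omega-\omega'|$, dominated convergence gives
\[
\int_{\Sp}\sup_{|r-1|\le\eps^{1/8}}\Big|\frac{r^2}{|\omega-r\omega'|}-\frac1{|\omega-\omega'|}\Big|\dd\omega'=o(1).
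\]
By Schur's test, $\mathcal N(u)-1$ equals $\frac3{4\pi}\int_{\Sp}\frac{u(\omega')-1}{|\omega-\omega'|}\dd\omega'$ up to $o(\eps)$ in $L^2(\Sp)$. This operator multiplies harmonics of degree $l$ by $3/(2l+1)$, which is at most $\frac35$ for $l\ge2$.
\end{proof}

We assign levels and radii to the charges by
\[
k_0=1,\qquad k_j=-\tfrac12\ \ (j\ge1),\qquad a_j=\eps q_j/k_j>0 .
\]
The balls $\OO_j=B_{2a_j}(y_j)$ are disjoint, and their union $\OO$ is compactly contained in $B_{1/4}$. Given $u_0,\dots,u_N\in\mathcal B$, we write $\tilde u_j(y)=u_j((y-y_j)/a_j)$ on $\OO_j$. We put $H_j=H(\tilde u_j-1)$ and $H_j'=H'(\tilde u_j-1)$, both extended by zero. The next lemma shows that a membrane has little effect if no net flux crosses it, even though its resistance is large.

\begin{lemma}\label{L:MEM}
Let $1\le\rho_j\le C\eps^{-4}$ and $A=(1+\sum_j\rho_jH_j')^{-1}$. Let $f\in W^{2,6}(\R^3)$ be supported in $\OO$, with $\norm{\Delta f}_{L^6}\le C\eps^{-1/2}$ and $\int H_j\Delta f\dd y=0$ for all $j$. Then the solution $h\in\dot H^1$ of
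\begin{equation}\label{H:EQ}
\Div(A\nabla h)=\Div((1-A)\nabla f)
\end{equation}
satisfies $\norm h_{L^6}\le C\eps^{3/2}$.
\end{lemma}

\begin{proof}
We use $y/\eps$ as the variable, divide $f$ and $h$ by $\eps$, and keep the notation. Then the radii $a_j$ are comparable to one and $\norm f_{W^{2,6}}\le C$. The function $w=h+f$ solves $\Div(A\nabla w)=\Delta f$, and we have to show $\norm w_{L^6}\le C$.

Let $\rho=\max\rho_j$ and $\mathcal E(v)=\int A|\nabla v|^2$. Split $\R^3$ into the interiors $D_j=\{\tilde u_j>1+\eta\}$, the union $\Sigma$ of the layers, and the exterior $D_e$. The sets $D_j$ and $D_e$ are uniformly Lipschitz, and $A=1$ on them. In particular, $\norm v_{L^6(D_e)}^2\le C\mathcal E(v)$ for $v\in\dot H^1$.

\emph{Step 1: A rough bound.} Along each ray from the center of $\OO_j$ we have $\int_{a_j/2}^{2a_j}A^{-1}\dd r\le C\rho$. In polar coordinates, therefore,
\[
\sup_{a_j/2\le r\le2a_j}|v(r\omega)|^2\le2|v(2a_j\omega)|^2+C\rho\int_{a_j/2}^{2a_j}A|\partial_rv|^2\dd r .
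\]
Integration over $\omega$ and the Sobolev inequality in $D_j$ give
\[
\norm v_{L^2(\Sigma)}^2\le C\eta\rho\,\mathcal E(v),\qquad\norm v_{L^6(D_j)}^2\le C\rho\,\mathcal E(v).
\]
Since $A\ge\eta/(2\rho)$, we also have $\norm v_{L^6(\R^3)}^2\le C\rho\eta^{-1}\mathcal E(v)$. Interpolation on $\Sigma$ yields $\norm v_{L^3(\OO)}^2\le C\rho\,\mathcal E(v)$.

For $\lambda\ge0$, let $\mathfrak m(\lambda)=|\OO\cap\{w>\lambda\}|$. Testing with $v=(w-\lambda)_+$ gives $\mathcal E(v)\le C\norm v_{L^3(\OO)}\mathfrak m(\lambda)^{1/2}$. Hence
\[
\mathfrak m(\lambda')\le C\rho^3(\lambda'-\lambda)^{-3}\mathfrak m(\lambda)^{3/2}\qquad\text{for }\lambda'>\lambda .
\]
Stampacchia's lemma, applied to $\pm w$, shows that $|w|\le C\rho$ in $\OO$.

\emph{Step 2: The energy.} Let $w_j$ be the mean of $w$ on $D_j$, and let $\bar w=w-\sum_jw_jH_j$. Step~1 gives $\norm{\bar w}_{L^6(\Sigma)}\le C\rho\eta^{1/6}\le C$. Therefore $\norm{\bar w}_{L^6(\R^3)}\le C\mathcal E(w)^{1/2}+C$. By the orthogonality assumption,
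\[
\mathcal E(w)=-\int\bar w\,\Delta f\le C\mathcal E(w)^{1/2}+C .
\]
Thus $\mathcal E(w)+\norm{\bar w}_{L^6}\le C$.

\emph{Step 3: The means.} We test the equation for $w$ with $H_j$. Since $\rho_jA\nabla H_j=(1-A)\nabla\tilde u_j$ in $\OO_j$, we get $\int_{\OO_j}(1-A)\nabla w\cdot\nabla\tilde u_j=0$. Let $\varsigma_j\in C_c^\infty(\OO_j)$ be a standard cut-off function that equals one on the concentric ball of radius $\frac32a_j$. Then
\[
-\int w\Div(\varsigma_j\nabla\tilde u_j)=\int\varsigma_jA\nabla w\cdot\nabla\tilde u_j=O(1).
\]
The left-hand side equals $-w_j\int H_j\Delta\tilde u_j+O(1)=4\pi a_j(1+o(1))w_j+O(1)$. Hence $|w_j|\le C$.
\end{proof}

\subsection{Proof of Theorem~\ref{THM:PROFILE}}
Let $\mathfrak S$ be the group generated by the rotation through $2\pi/N$ about the third coordinate axis and by the reflections of the second and of the third coordinate. Let $\mathcal Z$ be the set of all
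\[
(R,\vartheta,u_0,u_1,h)\in[R_1,\tfrac15]\times[-\vartheta_1,\vartheta_1]\times\mathcal B\times\mathcal B\times L^6(\R^3)
\]
such that $\norm h_{L^6}\le\eps^{5/4}$, the functions $u_0$ and $h$ are $\mathfrak S$-invariant, and $u_1$ is invariant under the two reflections. The functions $u_2,\dots,u_N$ are the rotated copies of $u_1$. The set $\mathcal Z$ is convex, and it is compact and metrizable in the weak topology. We construct a self-map of $\mathcal Z$ whose values carry the superscript $+$.

\medskip\noindent
\textbf{Step 1: The function $U$.} For an element of $\mathcal Z$, put
\begin{gather*}
g_j=3k_ja_j^{-2}H_j,\qquad g=\sum_jg_j,\qquad V_j=(-\Delta)^{-1}g_j=k_j\,\mathcal N(u_j)\Big(\frac{\cdot-y_j}{a_j}\Big),\\
U=\mathcal T(g+h),\qquad d=d(g+h),\qquad\nu=-\Delta U-g-h .
\end{gather*}
Lemma~\ref{L:T} gives
\begin{equation}\label{NU}
\Delta\nu=\tfrac14\Lambda U+d,\qquad\nabla U=\sum_j\nabla V_j+\mathcal Rg+O(\eps^{5/4}).
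\end{equation}
We have $\int g_j=4\pi\eps q_j(1+o(1))$ and $|\nabla V_j|\le C\eps(\eps+|y-y_j|)^{-2}$. Consequently $\eps^{-1}\mathcal Rg-\mathcal Rg_*\to0$ uniformly, and
\begin{equation}\label{GRAD}
\Big|\nabla\Big(U-\sum_jV_j\Big)\Big|\le C\eps\ \text{ in }\R^3,\qquad|\nabla(U-V_j)|\le C\eps\ \text{ in }B_{3a_j}(y_j).
\end{equation}
With $\mathcal F=\int H_1\partial_1(U-V_1)\big/\int H_1$, we also obtain
\begin{equation}\label{REDUCED}
\eps^{-1}d=c_1\vartheta+o(1),\qquad\eps^{-1}\mathcal F=\mathcal F_*(R,\vartheta)+o(1).
\end{equation}
Let $R^+$ and $\vartheta^+$ be the nearest-point projections of $R-\mathcal F$ and $\vartheta-d$ onto $[R_1,\frac15]$ and $[-\vartheta_1,\vartheta_1]$.

By \eqref{GRAD}, $\nu=-\Delta(U-\sum V_j)-h$ is bounded in $W^{-1,6}(B_2)$. By \eqref{NU}, $|\Delta\nu|\le C\sum_j\eps(\eps+|y-y_j|)^{-2}$ in $B_2$, so the Newton potential of $\mathbf 1_{B_2}\Delta\nu$ is bounded in $C^1$. Its sum with $\nu$ is harmonic in $B_2$. Hence
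\begin{equation}\label{NU:EST}
\norm\nu_{C^1(\overline{B_1})}\le C,\qquad\norm{\Delta\nu}_{L^\infty(B_1)}\le C\eps^{-1}.
\end{equation}

\medskip\noindent
\textbf{Step 2: The droplets.} Let $v_j(z)=k_j^{-1}(U-V_j)(y_j+a_jz)$. In $B_3$ we have $|\nabla v_j|\le C\eps^2$ and $\Delta v_j=-a_j^2k_j^{-1}(\nu+h)(y_j+a_jz)$. Thus $\norm{v_j-v_j(0)}_{W^{2,6}(B_2)}\le C\eps^2$. We define
\[
u_j^+=\mathcal N(u_j)+v_j-l_j=k_j^{-1}U(y_j+a_j\,\cdot)-l_j,
\]
where $l_j$ is the affine function for which $u_j^+-1=\Pi_2u_j^+$ on $\Sp$. Lemma~\ref{L:DROP} gives $\norm{u_j^+-1}_{L^2(\Sp)}\le\frac45\eps+C\eps^2$ and $\norm{u_j^+-u_*}_{W^{2,6}(B_2)}\le C\eps^{1/6}$. So $u_j^+\in\mathcal B$.

\medskip\noindent
\textbf{Step 3: The membranes.} The gradient of the Newton kernel is odd, so $\int H_j\nabla V_j=0$. Together with \eqref{GRAD} and Lemma~\ref{L:DROP}, this gives
\[
\int H_j\Lambda U=\int H_j\,(y-y_j)\cdot\nabla V_j+O(\eps^4)=-\frac{4\pi}5k_ja_j^3(1+o(1)).
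\]
Moreover, $\int H_j\Delta U=-\int H_j(g_j+\nu+h)=-4\pi k_ja_j(1+o(1))$. By \eqref{NU} and \eqref{REDUCED},
\[
\sigma_j:=\frac{\int H_j\Delta\nu}{\int H_j\Delta U}=\frac{a_j^2}{20}(1+o(1)),\qquad\rho_j:=\frac3{\sigma_ja_j^2}=\frac{60}{a_j^4}(1+o(1)).
\]
By symmetry, $\rho_1=\dots=\rho_N$. Let $A$ be as in Lemma~\ref{L:MEM}. With the cut-off functions $\varsigma_j$ from its proof, put
\[
f=\sum_j\varsigma_j\big[\nu-\sigma_jU-(\nu-\sigma_jU)(y_j)\big].
\]
Then $\int H_j\Delta f=0$ by the choice of $\sigma_j$. By \eqref{NU:EST} we have $|\Delta f|\le C\eps^{-1}+C\eps^2|h|$ on $\OO$, and hence $\norm{\Delta f}_{L^6}\le C\eps^{-1/2}$. Let $h^+$ be the solution of \eqref{H:EQ}. Lemma~\ref{L:MEM} gives $\norm{h^+}_{L^6}\le C\eps^{3/2}\le\eps^{5/4}$.

\medskip\noindent
\textbf{Step 4: The fixed point.} The construction preserves the symmetries, so it maps $\mathcal Z$ into itself. For fixed $\eps$ the map is continuous. Indeed, along a convergent sequence in $\mathcal Z$, the $u_j$ converge in $C^1$, $g$ converges uniformly, and $U,\nu$ converge weakly in $W^{2,6}_{\rm loc}$. Then the $\sigma_j$ converge, $A$ and $\nabla f$ converge uniformly, and $h^+$ converges in $\dot H^1$. So there is a fixed point.

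By \eqref{REDUCED} and Lemma~\ref{L:BAL}, neither $R$ nor $\vartheta$ is an endpoint of its interval. For instance, $R^+=R=\frac15$ would require $\mathcal F\le0$. It follows that $\mathcal F=d=0$.

Next, we integrate the gradient of $u_j=\mathcal N(u_j)+v_j-l_j$ against $H(u_j-1)$. The terms with $\nabla u_j$ and $\nabla\mathcal N(u_j)$ vanish, so $\nabla l_j$ is a multiple of $\int H_j\nabla(U-V_j)$. For $j=0$ this vector is zero by symmetry. For $j=1$ it is a multiple of $\mathcal Fe_1=0$. Thus each $l_j$ is a constant, and
\begin{equation}\label{U:LOCAL}
U=k_j(\tilde u_j+l_j)\qquad\text{in }\OO_j .
\end{equation}
In $\OO_j$ we therefore have $A\nabla g=3a_j^{-2}AH_j'\nabla U=\sigma_j(1-A)\nabla U$. As $-\Delta U=g+h+\nu$, we get
\[
-A\nabla\Delta U=\nabla\nu+A\nabla h-(1-A)\nabla f\qquad\text{in }\R^3 .
\]
By \eqref{H:EQ} and \eqref{NU}, this implies $\frac14\Lambda U+\Div(A\nabla\Delta U)=0$.

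\medskip\noindent
\textbf{Step 5: The mobility.} The function $h$ is harmonic outside $\overline\OO$. Hence Lemma~\ref{L:T}(b) gives $|D^iU|\le C(i)\eps|y|^{-i}$ for $|y|\ge\frac12$ and $i\ge0$. Combining this with \eqref{GRAD} and Lemma~\ref{L:DROP}, we obtain $l_j=o(1)$ and
\begin{equation}\label{U:SHAPE}
U=\sum_jk_ju_*\Big(\frac{\cdot-y_j}{a_j}\Big)+o(1)\qquad\text{uniformly on }\R^3 .
\end{equation}
Define
\[
m(s)=\Big(1+\sum_{j=0}^1\rho_jH'\big(s/k_j-l_j-1\big)\Big)^{-1}.
\]
This smooth positive function equals one except within distance $o(1)$ of $1$ and $-\frac12$. By \eqref{U:SHAPE}, $U$ takes values near $1$ only in $\OO_0$, and values near $-\frac12$ only in $\OO_1,\dots,\OO_N$. So \eqref{U:LOCAL} gives $m(U)=A$, which proves \eqref{PROFILE}. We have $U\in C^{1,1/2}_{\rm loc}$ and $\Delta U\in H^1_{\rm loc}$. Schauder estimates, applied in turn to $\Delta U$ and $U$, show that $U$ is smooth.

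In $B_{1/2}$ we have $\Delta^2(u_0-u_*)=-\frac14a_0^4\Lambda u_0$, so $u_0-u_*=o(1)$ in $C^2(\overline{B_{1/4}})$. By symmetry, $\nabla u_0(0)=0$. In view of \eqref{U:SHAPE}, the origin is the only maximum point of $U$, and it is non-degenerate. Moreover, $U(0)=\frac32+o(1)$ and $\min U=-\frac34+o(1)$. We fix a small $\eps$ and replace $U$ and $m$ by $U/U(0)$ and $m(U(0)\,\cdot)$. The new mobility differs from one only near $\frac23$ and $-\frac13$, and (i)--(iii) follow. \qed

\section{Auxiliary evolution problems}\label{S:AUX}

From now on, $m$ and $U$ are those of Theorem~\ref{THM:PROFILE}, and the local notation of Section~\ref{S:PROFILE} is no longer in use. We work on the time interval $J=[t_0,0)$, where $t_0=-r_0^4$ and $r_0\in(0,1)$ is small. The similarity variables are
\[
r=(-t)^{1/4},\qquad y=x/r,\qquad s=\ln(t_0/t)\in[0,\infty).
\]
Then $r=r_0e^{-s/4}$ and $r^4\partial_t=\DD:=\partial_s+\frac14\Lambda$. A function is denoted by the same letter in both sets of variables. We write $I_n=[n,n+1]$ for $n\in\mathbb N_0$.

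\subsection{The linearization at the profile}
Let
\[
X=\{v\in C(\R^3):\nabla v\in\dot H^1\},\qquad\norm v_X=|v(0)|+\norm{\Delta v}_{L^2}.
\]
The space $C_c^\infty(\R^3)$ is dense in $X$. Indeed, it is dense modulo constants, and constants are limits of dilated cut-off functions. In the variables $(y,s)$, set
\begin{gather*}
[v]_n=\sup_{I_n}\norm v_X+\norm{\DD v}_{L^2(\R^3\times I_n)}+\norm{\Delta^2v}_{L^2(\R^3\times I_n)},\\
\mathcal Pv=\DD v+\Delta^2v+\mathcal Av,\qquad\mathcal Av=\Div\big((m(U)-1)\nabla\Delta v+m'(U)v\nabla\Delta U\big).
\end{gather*}
The coefficients of $\mathcal A$ are smooth and supported in $\overline{B_{1/2}}$.

\begin{lemma}\label{L:LIN}
There are $\gamma\in(0,\frac1{2p+4})$, a finite-dimensional space $X_0\subset C_c^\infty(\R^3)$ and a linear map $g\mapsto v$ such that
\[
\mathcal Pv=g,\qquad v(0)\in X_0,\qquad\sup_ne^{\gamma n}[v]_n\le C\sup_ne^{\gamma n}\norm g_{L^2(\R^3\times I_n)}
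\]
whenever the right-hand side is finite. If a sequence of sources is bounded in this norm and converges in distributions, then the solutions converge in distributions to the solution for the limit.
\end{lemma}

\begin{proof}
For $v_0\in X$, let $v^0$ solve $(\DD+\Delta^2)v^0=0$ with datum $v_0$. In the variables $(x,t)$ it is given by convolution with $\KK$. Applying \ref{T2} to $v-v^0$ in these variables, we obtain a solution of $\mathcal Pv=g$ on $I_0$ with $v(0)=v_0$ and $[v]_0\le C(\norm{v_0}_X+\norm g_{L^2})$.

For $g=0$, put $Sv_0=v(1)$ and $S_0v_0=v^0(1)$. Scaling gives $\norm{\Delta S_0v_0}_{L^2}\le e^{-1/8}\norm{\Delta v_0}_{L^2}$. So, up to an operator of rank one, $S_0$ has norm at most $e^{-1/8}$ on $X$. The operator $S-S_0$ is compact. Indeed, for $\norm{v_0}_X\le1$, the function $(v-v^0)(1)$ is bounded in $H^3_{\rm loc}$ by interior regularity. It also decays rapidly at infinity with all derivatives, by Duhamel's formula for $(\DD+\Delta^2)(v-v^0)=-\mathcal Av$.

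Hence the spectrum of $S$ in $\{|\lambda|>e^{-1/8}\}$ consists of isolated eigenvalues of finite multiplicity. Choose $0<\gamma<\min\{\frac18,\frac1{2p+4}\}$ such that none of them has modulus $e^{-\gamma}$. Let $\Pi$ be the spectral projection for $\{|\lambda|>e^{-\gamma}\}$. It has finite rank, so by density there is a space $X_0\subset C_c^\infty$ that $\Pi$ maps isomorphically onto $\Pi X$.

The values of a solution satisfy $v(n+1)=Sv(n)+b_n$, where $\norm{b_n}_X\le C\norm g_{L^2(\R^3\times I_n)}$. We choose $v(0)\in X_0$ with $\Pi v(0)=-\sum_{i\ge0}S^{-i-1}\Pi b_i$. Then
\[
v(n)=S^n(1-\Pi)v(0)+\sum_{i<n}S^{n-1-i}(1-\Pi)b_i-\sum_{i\ge n}S^{n-1-i}\Pi b_i,
\]
and the estimate follows by summing geometric series. These series converge uniformly on bounded sets of sources, which gives the last assertion.
\end{proof}

\subsection{The singular part of the potential}
Fix $\ell\in(0,\frac1{10})$ with $U\ge\frac78$ on $B_{5\ell}$. Let $B=B_{4\ell}$ and $c_2=\min\{\frac1{16},\frac12c_0\ell^2\}$. Any function $u$ with $|u-U|\le c_2$ on $B_1$ then satisfies
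\begin{equation}\label{RANGES}
u>\tfrac34\ \text{ on }B_{5\ell},\qquad-\tfrac34<u\le1-c_2\ \text{ on }B_1\setminus B_\ell,\qquad|u|<\tfrac14\ \text{ on }B_1\setminus B_{1/2}.
\end{equation}
Choose cut-off functions $\zeta_1\in C_c^\infty(B_{2\ell})$ and $\zeta_2\in C_c^\infty(B)$ with $\zeta_1=1$ on $B_\ell$ and $\zeta_2=1$ on $B_{3\ell}$.

Let $P(\sigma)=\int_0^\sigma mF''$. Then $P=F'$ on $[-\frac14,\frac14]$, and the bulk equation reads
\begin{equation}\label{BULK}
\partial_t\phi+\Div(m(\phi)\nabla\Delta\phi)=\Delta P(\phi).
\end{equation}
Take a cut-off function $\lambda$ that vanishes on $(-\infty,1-c_2]$ and equals one near $1$. Set $f(\sigma)=\int_0^\sigma\lambda\,(F''+C_0)$. Then $f$ is nondecreasing on $(-\infty,1)$, and $0\le f(\sigma)\le C(1-\sigma)^{-p}$. Since $P-f$ is affine near $1$, there is $P_0\in C_c^\infty(\R)$ with $P=P_0+f$ on $[-\frac34,1)$.

For $k\in\mathbb N$, we cut off $f'$ in $(1-\frac1k,1)$. This gives a smooth nondecreasing function $f_k$ on $\R$ with compactly supported derivative, such that $f_k=f$ on $(-\infty,1-\frac1k]$ and $0\le f_k\le f$ on $(-\infty,1)$. We put $P_k=P_0+f_k$ and note that $P_k'\ge-C$.

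Let $\delta(s)=\delta_0e^{-\gamma s}$, where $\delta_0\in(0,c_2)$ is small. We always assume $k\ge1/\delta_0$ and $r_0^2\le\delta_0^{p+2}$. By the choice of $\gamma$, we then have $r^2\le\delta^{p+2}$ for all $s$. From here on, constants $C$ are independent of $\delta_0$, $r_0$, $k$ and $n$.

Suppose that $[v]_n\le\delta(n)$ for all $n$. Then $|v|\le C_*\delta$ on $B_1$ for a constant $C_*$. With a cut-off function $\varsigma\in C_c^\infty(B_2)$ that equals one on $B_1$, define
\[
\bar z(y,s)=-(C_*+1)\,\delta\;\varsigma\Big(y\sqrt{c_0/((C_*+1)\delta)}\Big).
\]
For small $\delta_0$ it is supported in $B_\ell$. Theorem~\ref{THM:PROFILE}(ii) and scaling give
\begin{equation}\label{ZBAR}
U+v+\bar z\le1-\delta\ \text{ on }B_1,\qquad\norm{\bar z}_{H^1}+\norm{\partial_s\bar z}_{L^2}\le C\delta^{5/4},\qquad\norm{\bar z}_{H^3}\le C\delta^{1/4}.
\end{equation}
Consider the problem
\begin{equation}\label{Z:EQ}
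\partial_sz+\Delta^2z=r^2\Delta\big(\zeta_1f_k(U+v+z)\big)\ \text{ in }B,\qquad z=\Delta z=0\ \text{ on }\partial B,\qquad z(0)=\bar z(0).
\end{equation}
As $f_k$ is Lipschitz, it has a unique solution in $C(L^2)\cap L^2(H^2\cap H^1_0)$ on bounded intervals, which depends continuously on $v\in L^2(L^2(B))$. Applying linear regularity twice, we see that $z\in L^2(H^4)\cap H^1(L^2)\subset C(H^2)$. The next lemma shows that $z$ is superlinear in $\delta$, uniformly in $k$.

\begin{lemma}\label{L:Z}
The function $Z=\zeta_2z$, extended by zero, satisfies
\begin{equation}\label{ZZ:EQ}
(\DD+\Delta^2)Z=r^2\Delta\big(\zeta_1f_k(U+v+Z)\big)+\mathcal G(v),
\end{equation}
where $\mathcal G(v)=[\Delta^2,\zeta_2]z+\frac14\Lambda Z$. Moreover,
\[
\sup_{I_n}\norm Z_{H^{-1}(\R^3)}+\norm{\mathcal G(v)}_{L^2(\R^3\times I_n)}\le C\delta(n)^{5/4}.
\]
\end{lemma}

\begin{proof}
The equation is immediate. Test \eqref{Z:EQ} with the inverse Dirichlet Laplacian of $z-\bar z$. Monotonicity gives
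\[
f_k(U+v+z)(z-\bar z)\ge f_k(U+v+\bar z)(z-\bar z),
\]
and $0\le r^2f_k(U+v+\bar z)\le Cr^2\delta^{-p}\le C\delta^2$ by \eqref{ZBAR}. Hence
\[
\frac{\mathrm d}{\mathrm ds}\norm{z-\bar z}_{H^{-1}(B)}^2+\norm{\nabla(z-\bar z)}_{L^2(B)}^2\le C\delta^{5/2}.
\]
Since $B\subset B_1$, the second term is at least $\pi^4\norm{z-\bar z}_{H^{-1}(B)}^2$, and $\frac52\gamma<\pi^4$. It follows that
\[
\sup_{I_n}\norm z_{H^{-1}(B)}+\norm z_{L^2(I_n;H^1(B))}\le C\delta(n)^{5/4}.
\]
In $B\setminus\overline{B_{2\ell}}$, the function $z$ solves $\partial_sz+\Delta^2z=0$ with zero initial value. Interior estimates therefore give the same bound for $[\Delta^2,\zeta_2]z$ in $L^2(\R^3\times I_n)$.
\end{proof}

\subsection{A linear bulk-surface problem}

\begin{lemma}\label{L:OUT}
Let $\mathbf g\in L^2(J;\HH^1_K)$ and $\mathbf h\in H^1(J;\LL^2)$ with $\mathbf h(t_0)\in\HH^1_L$, and put
\[
\mathfrak n=\norm{\mathbf g}_{L^2(J;\HH^1)}+\norm{\partial_t\mathbf h}_{L^2(J;\LL^2)}+\norm{\mathbf h(t_0)}_{\HH^1}.
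\]
There is a unique pair $\mathbf w\in H^1(J;\HH^1_K)$, $\bm\pi\in L^\infty(J;\HH^1_L)$ with $\mathbf w(t_0)=0$ and
\begin{equation}\label{OUT}
(\partial_t\mathbf w,\bm\zeta)+(\bm\pi,\bm\zeta)_L=(\mathbf g,\bm\zeta),\qquad(\bm\pi,\bm\eta)=(\mathbf w,\bm\eta)_K+(\mathbf w+\mathbf h,\bm\eta)
\end{equation}
for all $\bm\zeta\in\HH^1_L$ and $\bm\eta\in\HH^1_K$. It satisfies
\[
\norm{\partial_t\mathbf w}_{L^2(J;\HH^1)}+\norm{\mathbf w}_{L^\infty(J;\HH^2)}+\norm{\bm\pi}_{L^\infty(J;\HH^1)}+\norm{\bm\pi}_{L^2(J;\HH^2)}\le C\mathfrak n,
\]
and $\norm{\partial_t\mathbf w-\mathbf g}_{L^2(J;\LL^2)}\le o(1)\,\mathfrak n$ as $r_0\to0$.
\end{lemma}

\begin{proof}
Let $\mathcal S:(\HH^1_K)'\to\HH^1_K$ be the solution operator of the coercive form $(\cdot,\cdot)_K+(\cdot,\cdot)$, and let $\norm\cdot_*$ be the corresponding dual norm. Then \eqref{OUT} is equivalent to $\mathbf w=\mathcal S(\bm\pi-\mathbf h)$ and
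\[
(\mathcal S\partial_t\bm\pi,\bm\zeta)+(\bm\pi,\bm\zeta)_L=(\mathbf g+\mathcal S\partial_t\mathbf h,\bm\zeta),\qquad\bm\pi(t_0)=\mathbf h(t_0).
\]
We use a Galerkin scheme in $\HH^1_L$. Its mass matrix is positive definite because $\HH^1_K$ is dense in $\LL^2$. Testing with $\partial_t\bm\pi$ gives
\[
\int_J\norm{\partial_t\bm\pi}_*^2\dd t+\sup_J(\bm\pi,\bm\pi)_L\le C\mathfrak n^2 .
\]
By Ehrling's lemma, this bounds $\bm\pi$ in $L^\infty(J;\HH^1)$, and existence follows. Testing with $\bm\pi$ gives uniqueness, and \ref{T1} gives the $\HH^2$ bounds. Finally, $\partial_t\mathbf w-\mathbf g$ is bounded by $C\mathfrak n$ in $L^2(J;\HH^1)$ and by $Cr_0^2\mathfrak n$ in $L^2(J;(\HH^1_L)')$. Ehrling's lemma yields the last claim.
\end{proof}

\section{Loss of the separation property}\label{S:PROOF}

\begin{proof}[Proof of Theorem~\ref{THM}]
Part (II) follows from (I) and Proposition~\ref{P:WS}, so we prove (I).

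After a translation, $\overline{B_{6\varrho}}\subset\Om$ for a small $\varrho>0$. For $i=1,2,3$, take a cut-off function $\chi_i\in C_c^\infty(B_{2i\varrho})$ with $\chi_i=1$ on $B_{(2i-1)\varrho}$ and $|\nabla\chi_i|\le2/\varrho$. These are functions of $x$. Put $\Om'=\Om\setminus\overline{B_{2\varrho}}$.

We choose the parameters in the order $\varrho$, $M$, $\delta_0$, $r_0$, where $M$ appears in \eqref{SET:W} below. The choices do not depend on $k$. Constants $C$ may depend on $\varrho$, and constants $C'$ also on $M$ and $\delta_0$. We take $r_0<\varrho$ so small that the elements of $X_0$ are supported in $B_{\varrho/r_0}$.

\medskip\noindent
\textbf{Step 1: The ansatz.} Let $\mathcal C$ be the set of pairs $(v,\mathbf w)$, with $\mathbf w=(w,\psi)$, such that
\begin{gather}
v(0)\in X_0,\qquad[v]_n\le\delta(n)\ \text{ for all }n,\label{SET:V}\\
\norm{\partial_tv}_{L^2(\Om'\times J)}+\norm v_{L^2(J;H^4(\Om'))}\le1,\label{SET:VOUT}\\
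\mathbf w(t_0)=0,\qquad\norm{\partial_t\mathbf w}_{L^2(J;\LL^2)}\le1,\qquad\norm{\mathbf w}_{L^\infty(J;\HH^2)}+\norm w_{L^\infty(J;H^3(B_{2\varrho}))}\le M .\label{SET:W}
\end{gather}
Condition \eqref{SET:V} is in the variables $(y,s)$, and the others are in $(x,t)$. The set $\mathcal C$ is convex. By the Aubin--Lions lemma, it is compact in $C_{\rm loc}(\R^3\times[0,\infty))\times C(\overline J;\LL^2)$.

Let $r_n=r_0e^{-n/4}$, and let $J_n\subset J$ correspond to $I_n$. In the variables $(x,t)$, \eqref{SET:V} implies
\[
r_n^{1/2}\norm{D^2v}_{L^\infty(J_n;L^2)}+r_n^{-1/2}\norm{D^3v}_{L^2(J_n;L^2)}+r_n^{-3/2}\norm{\partial_tv}_{L^1(J_n;L^2)}\le C\delta(n).
\]
By Agmon's inequality $\norm u_{L^\infty}\le C\norm u_{L^2}^{1/4}\norm{D^2u}_{L^2}^{3/4}$, the function $v$ changes by at most $C\delta(n)$ in $L^\infty(\R^3)$ during $J_n$. Summing over $n$ and using $v(0)\in X_0$, we get
\begin{equation}\label{V:PHYS}
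\norm v_{L^\infty(\R^3\times J)}\le C\delta_0,\qquad\norm{v(t)}_{H^2(\R^3)}\le Cr^{-1/2},\qquad\norm v_{L^2(J;H^3(\R^3))}\le Cr_0^{1/2}.
\end{equation}
Also $\norm{\mathbf w(t)}_{\LL^2}\le r_0^2$, so interpolation gives
\begin{equation}\label{W:SMALL}
\norm{\mathbf w(t)}_{\LL^\infty}+\norm{\mathbf w(t)}_{\HH^1}\le C'r_0^{1/2}\le\tfrac1{16}.
\end{equation}

Let $Z$ be the function of Lemma~\ref{L:Z}. We have no uniform $H^2$ bound for it yet, so we truncate. With norms taken in $y$, put
\[
\tilde Z(s)=Z(s)\min\big\{1,\ \delta_0^{-1/10}/\norm{Z(s)}_{H^2}\big\}.
\]
As $H^{11/7}(\R^3)\subset L^\infty(\R^3)$, we have $\norm{\tilde Z}_{L^\infty}\le C\norm{\tilde Z}_{H^{-1}}^{1/7}\norm{\tilde Z}_{H^2}^{6/7}\le C\delta_0^{1/20}$. For small $\delta_0$, therefore,
\begin{equation}\label{SMALL}
|v|+|\tilde Z|\le c_2\qquad\text{everywhere}.
\end{equation}
Our ansatz is
\[
\phi=\chi_3(U+v+\tilde Z)+(1-\chi_1)w .
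\]
Theorem~\ref{THM:PROFILE}(iii) and the bounds above show that $\phi$ is uniformly bounded, that $|\phi|\le\frac14$ for $|x|\ge r/2$, and that $\norm{\phi(t)}_{H^2(\Om)}\le C'r^{-1/2}$. Since $\norm{\nabla\phi}_{L^4}^2\le C\norm\phi_{L^\infty}\norm\phi_{H^2}$, we obtain
\begin{equation}\label{Q:EST}
q:=\Delta_x(\chi_2P_0(\phi))+[\Delta_x^2,\chi_1]w,\qquad\norm{q(t)}_{L^2(\R^3)}\le C'r^{-1/2}.
\end{equation}

\medskip\noindent
\textbf{Step 2: The fixed point.} In the variables $(y,s)$, let
\[
\mathcal Q(v)=-\mathbf 1_{B_1}\Div\Big[\big(m(U+v)-m(U)\big)\nabla\Delta v+\big(m(U+v)-m(U)-m'(U)v\big)\nabla\Delta U\Big].
\]
The bracket vanishes on $B_1\setminus B_{1/2}$ by \eqref{RANGES}. The Sobolev embeddings give $\norm{\mathcal Q(v)}_{L^2}\le C\norm v_{H^2(B_1)}\norm v_{H^4(B_1)}$. Let $v^+$ be the solution, given by Lemma~\ref{L:LIN}, of
\begin{equation}\label{V:EQ}
\mathcal Pv^+=\mathcal Q(v)-\mathcal G(v)+r^4q .
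\end{equation}
In $L^2(\R^3\times I_n)$, the right-hand side is bounded by
\[
C\delta(n)^2+C\delta(n)^{5/4}+C'r_n^2\le C\delta_0^{1/4}\delta(n)
\]
if $r_0$ is small. Thus $v^+$ satisfies \eqref{SET:V} for small $\delta_0$, and hence \eqref{V:PHYS}. In the variables $(x,t)$, the function $(1-\chi_1)v^+$ vanishes at $t_0$ and satisfies
\[
(\partial_t+\Delta^2)\big((1-\chi_1)v^+\big)=(1-\chi_1)q-[\Delta^2,\chi_1]v^+ .
\]
By \eqref{V:PHYS} and \eqref{Q:EST}, the right-hand side is bounded by $C'r_0^{1/2}$ in $L^2(\R^3\times J)$. So \ref{T2} gives \eqref{SET:VOUT} for $v^+$.

Let $(\mathbf w^+,\bm\pi)$ be the solution from Lemma~\ref{L:OUT} for
\[
\mathbf g=\big(-[\Delta_x^2,\chi_3](U+v),\ 0\big),\qquad\mathbf h=\big((1-\chi_2)P_0(\phi),\ G'(\psi)\big)-\mathbf w .
\]
On $\Om'$, all $x$-derivatives of $U(x/r)$ are uniformly bounded, and so is $\partial_t[U(x/r)]=-\Delta_x^2[U(x/r)]$. Moreover, $\mathbf h(t_0)=((1-\chi_2)P_0(\chi_3U),0)$ lies in $C_c^\infty(\Om)\times\{0\}$. Hence \eqref{SET:VOUT}, the bound on $\partial_t\mathbf w$ and \eqref{W:SMALL} give $\mathfrak n\le C$, with $C$ independent of $M$. By \eqref{V:PHYS}, $\norm{\mathbf g}_{L^2(J;\LL^2)}\le Cr_0^{1/2}$. Lemma~\ref{L:OUT} now yields
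\[
\norm{\mathbf w^+}_{L^\infty(J;\HH^2)}\le C,\qquad\norm{\partial_t\mathbf w^+}_{L^2(J;\LL^2)}\le1
\]
for small $r_0$. Let $\pi_\Om$ be the bulk component of $\bm\pi$. In $B_{3\varrho}$, the function $-\Delta w^+=\pi_\Om-w^++w$ is bounded by $C$ in $L^\infty(J;H^1)$. Thus $w^+$ is bounded by $C$ in $L^\infty(J;H^3(B_{2\varrho}))$. We choose $M$ larger than the sum of these two constants.

We have obtained a self-map $(v,\mathbf w)\mapsto(v^+,\mathbf w^+)$ of $\mathcal C$. Along a convergent sequence in $\mathcal C$, the functions $z$ and $\tilde Z$ converge in $L^2(I_n;H^2)$ for each $n$. All sources stay bounded in the norms above and converge in distributions. By Lemmas~\ref{L:LIN} and~\ref{L:OUT} and the compactness of $\mathcal C$, the map is continuous. We fix one of its fixed points.

Put $u=U+v+Z$. Adding \eqref{PROFILE}, \eqref{ZZ:EQ} and \eqref{V:EQ}, we find
\begin{equation}\label{INNER}
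(\DD+\Delta^2)u+\mathbf 1_{B_1}\Div\big((m(U+v)-1)\nabla\Delta(U+v)\big)=r^2\Delta(\zeta_1f_k(u))+r^4q .
\end{equation}

\medskip\noindent
\textbf{Step 3: The truncation is inactive.} This step is in the variables $(y,s)$. The function $s\mapsto\norm{Z(s)}_{H^2}$ is continuous, and it is less than $\delta_0^{-1/10}$ at $s=0$. Suppose that it first reaches this value at $s_*$. On $[0,s_*]$ we have $\tilde Z=Z$, so $\phi=u$ on $B_1$. By \eqref{SMALL} and \eqref{RANGES}, equation \eqref{INNER} becomes
\[
\DD u=\Delta\varpi,\qquad\varpi=-\Delta u+r^2P_k(u)\qquad\text{in }B_{5\ell}\times[0,s_*].
\]
By \ref{T3}, $u$ is smooth there. In a fixed neighborhood of $\partial B$, we have $P_k(u)=P_0(u)$ and $u(0)=U+v(0)$. We apply \ref{T3} on $s$-intervals of bounded length, rescaled to unit size. It shows that all derivatives of $u$ and $\varpi$ on $\partial B$ are bounded, independently of $\delta_0,r_0,k,s_*$. Thus all boundary terms below are $O(1)$.

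Since $\Delta\DD=\DD\Delta+\frac12\Delta$ and $\DD r^2=-\frac12r^2$, we have
\[
\DD\varpi+\tfrac12\varpi=-\Delta^2\varpi+r^2P_k'(u)\Delta\varpi .
\]
Multiply by $-\Delta\varpi$, integrate over $B$ and use $P_k'\ge-C$. With norms in $L^2(B)$, this gives
\[
\frac12\frac{\mathrm d}{\mathrm ds}\norm{\nabla\varpi}^2+\frac38\norm{\nabla\varpi}^2+\norm{\nabla\Delta\varpi}^2\le Cr^2\norm{\Delta\varpi}^2+C .
\]
By Poincar\'e's inequality, $\norm{\Delta\varpi}^2\le C\norm{\nabla\Delta\varpi}^2+C$. So the first term on the right can be absorbed for small $r_0$. By \eqref{ZBAR}, $\norm{u(0)}_{H^3(B)}\le C$ and $u(0)\le1-\delta_0\le1-\frac1k$. Hence $\norm{\nabla\varpi(0)}\le C+C'r_0^2\le C$, and we conclude that
\begin{equation}\label{VARPI}
\norm{\varpi(s)}_{H^1(B)}\le C\qquad\text{on }[0,s_*].
\end{equation}
Multiplying the definition of $\varpi$ by $-\Delta u$, we get
\[
\norm{\Delta u}^2\le\norm\varpi\norm{\Delta u}+Cr^2\norm{\nabla u}^2+C .
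\]
Thus $\norm u_{H^2(B)}\le C$, and so $\norm{Z(s_*)}_{H^2}\le C$. For small $\delta_0$, this contradicts the definition of $s_*$. Therefore $\tilde Z=Z$, and \eqref{VARPI} holds, for all $s\ge0$.

\medskip\noindent
\textbf{Step 4: The equation for $\phi$.} We have $\phi=u$ for $|x|\le r$ and $|\phi|\le\frac14$ for $|x|\ge r/2$. Moreover, $m(U+v)=m(u)=1$ on $B$, and $Z=0$ outside $B$. In the variables $(x,t)$, equations \eqref{INNER} and \eqref{OUT} therefore give, in $\Om$,
\begin{align*}
(\partial_t+\Delta^2)u+\Div\big((m(\phi)-1)\nabla\Delta\phi\big)&=\Delta\big(f_k(\phi)+\chi_2P_0(\phi)\big)+[\Delta^2,\chi_1]w,\\
(\partial_t+\Delta^2)w&=\Delta\big((1-\chi_2)P_0(\phi)\big)-[\Delta^2,\chi_3]u .
\end{align*}
We multiply these equations by $\chi_3$ and $1-\chi_1$ and add them. The commutators cancel, so $\phi$ solves \eqref{BULK} with $P_k$ in place of $P$.

Outside $B_{6\varrho}$ we have $\phi=w$, $\mathbf g=0$ and $\mathbf w+\mathbf h=\mathbf W'(\bm\phi)$, where $\bm\phi=(\phi,\psi)$. Thus $\bm\phi$ and $\bm\pi$ satisfy \eqref{WF} for all test functions that vanish on $B_{6\varrho}$.

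\medskip\noindent
\textbf{Step 5: The limit $k\to\infty$.} We now write the index $k$. For every $t_1<0$, the sequence $\phi_k$ is bounded in $L^\infty(t_0,t_1;H^2(\Om))$. The time derivatives of $v_k$ and $\mathbf w_k$ are controlled by \eqref{SET:V} and \eqref{SET:W}, and $\DD u_k$ is bounded in $L^\infty(H^{-1}(B))$ by \eqref{VARPI}. By the Aubin--Lions lemma, a subsequence of $\phi_k$ converges to a continuous function $\phi$, uniformly on $\overline\Om\times[t_0,t_1]$ for every $t_1<0$. We may assume that $(v_k,\mathbf w_k)$ converges in $\mathcal C$, and that $(\mathbf w_k,\bm\pi_k)$ converges weakly-$*$ in the spaces of Lemma~\ref{L:OUT}. The limit satisfies $\phi\ge-\frac34$ and $|\psi|\le\frac1{16}$.

The initial value is $\psi_0=0$ and
\[
\phi_0=\chi_3\,\big(U+v(0)+\bar z(0)\big)(\cdot/r_0)\in C_c^\infty(\Om),\qquad-\tfrac34\le\phi_0\le1-\delta_0 .
\]
Since $|\nabla_x[U(x/r_0)]|\le C_1/|x|$, we have $\norm{\phi_0}_{H^1(\Om)}=O(\varrho^{1/2})$, with a constant independent of $\varrho$. This is less than $\eps_*$ if $\varrho$ was chosen small.

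The function $\mathsf M(t)=\max_{\overline\Om}\phi(\cdot,t)$ is continuous on $J$, and $\mathsf M(t_0)<1$. By \eqref{SET:V} and Lemma~\ref{L:Z},
\[
\norm{\phi(r\,\cdot,t)-U}_{H^{-1}(B)}\le C\delta(s)\longrightarrow0\qquad\text{as }t\nearrow0 .
\]
Testing with nonnegative functions concentrated near the origin gives $\liminf_{t\nearrow0}\mathsf M(t)\ge U(0)=1$. Let $t_*$ be the first time in $J$ with $\mathsf M(t_*)=1$, and let $t_*=0$ if there is none. In both cases,
\[
\mathsf M<1\ \text{ on }[t_0,t_*),\qquad\lim_{t\nearrow t_*}\mathsf M(t)=1 .
\]

Let $t_1<t_*$. For large $k$ we have $P_k(\phi_k)=P(\phi_k)$ on $\Om\times[t_0,t_1]$, and these functions converge uniformly. The term $(m(\phi_k)-1)\nabla\Delta\phi_k$ involves only $U+v_k$, so it converges weakly. Hence $\phi$ solves \eqref{BULK}. Where $|x|<5\ell r$ or $|x|>r/2$ we have $m(\phi)=1$. Where $4\ell r<|x|<r$, the function $\phi=U+v$ belongs to $L^2(H^4)\cap H^1(L^2)$. By \ref{T3}, $\phi$ is smooth in $\Om\times[t_0,t_*)$.

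Put $\mu=-\Delta\phi+F'(\phi)$, and let $\theta$ be the surface component of $\bm\pi$. Outside $B_{6\varrho}$ we have $(\bm\phi,\bm\mu)=(\mathbf w,\bm\pi)$, with the regularity stated in Lemma~\ref{L:OUT}. By Step~4 and a partition of unity, \eqref{WF} holds for all test functions. So $(\bm\phi,\bm\mu)$ is a separated strong solution on $[t_0,t_1]$. After a shift in time, (I) holds with $T=t_*-t_0\le r_0^4<\eps_*$.
\end{proof}

\appendix
\section{Weak-strong uniqueness}\label{S:APP}

We use the relative energy method, compare \cite{LT}.

\begin{proposition}\label{P:WS}
Assume \ref{A1} and \ref{A2}, and let $m$ be positive and Lipschitz on $[-1,1]$. A weak solution $(\bm\phi,\bm\mu)$ and a separated strong solution $(\bar{\bm\phi},\bar{\bm\mu})$ on $[0,T]$ with the same initial datum coincide.
\end{proposition}

\begin{proof}
Put $\mathbf d=\bm\phi-\bar{\bm\phi}$ and $\mathbf e=\bm\mu-\bar{\bm\mu}$. With products taken componentwise, let
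\[
\mathbf r=\mathbf W'(\bm\phi)-\mathbf W'(\bar{\bm\phi})-\mathbf W''(\bar{\bm\phi})\mathbf d,\qquad
E_{\rm rel}=E(\bm\phi)-E(\bar{\bm\phi})-\langle\bar{\bm\mu},\mathbf d\rangle .
\]
The second equation in \eqref{WF} shows that $\bar{\bm\mu}\in H^1(0,T;(\HH^1_K)')$ and
\[
\langle\partial_t\bar{\bm\mu},\mathbf d\rangle=(\mathbf e-\mathbf r,\partial_t\bar{\bm\phi})=-(\bar{\bm\mu},\mathbf e)_{L,[\bar\phi]}-(\mathbf r,\partial_t\bar{\bm\phi}).
\]
The function $\langle\bar{\bm\mu},\mathbf d\rangle$ is continuous and vanishes at $t=0$. By mollification in time, its derivative is $\langle\partial_t\bar{\bm\mu},\mathbf d\rangle+\langle\partial_t\mathbf d,\bar{\bm\mu}\rangle$. We combine this with \eqref{WF}, \eqref{EI} and the energy equality for $\bar{\bm\phi}$. The result is
\[
E_{\rm rel}(t)+\int_0^t(\mathbf e,\mathbf e)_{L,[\phi]}\le\int_0^t(\mathbf r,\partial_t\bar{\bm\phi})-\int_0^t\!\!\int_\Om(m(\phi)-m(\bar\phi))\nabla\bar\mu\cdot\nabla(\mu-\bar\mu).
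\]
Since $\bar{\bm\phi}$ is separated, $|\mathbf r|\le C(1+|\mathbf W'(\bm\phi)|)|\mathbf d|^2$ in each component. By H\"older's inequality and $\HH^1\subset\LL^6$,
\[
|(\mathbf r,\partial_t\bar{\bm\phi})|+\norm{(m(\phi)-m(\bar\phi))\nabla\bar\mu}_{L^2(\Om)}^2\le b\,\norm{\mathbf d}_{\HH^1}^2,
\]
where $b=C(1+\norm{\mathbf W'(\bm\phi)}_{\LL^2})\norm{\partial_t\bar{\bm\phi}}_{\HH^1}+C\norm{\bar\mu}_{H^2(\Om)}^2\in L^1(0,T)$. Hence
\[
E_{\rm rel}(t)+\frac12\int_0^t(\mathbf e,\mathbf e)_{L,[\phi]}\le C\int_0^tb\,\norm{\mathbf d}_{\HH^1}^2 .
\]
Semiconvexity and Ehrling's lemma give $E_{\rm rel}\ge\frac14\norm{\mathbf d}_{\HH^1}^2-C\norm{\mathbf d}_{(\HH^1_L)'}^2$. By \eqref{WF}, $\norm{\partial_t\mathbf d}_{(\HH^1_L)'}^2\le C(\mathbf e,\mathbf e)_{L,[\phi]}+Cb\norm{\mathbf d}_{\HH^1}^2$. So for every $\lambda>0$,
\[
\norm{\mathbf d(t)}_{(\HH^1_L)'}^2\le\lambda\int_0^t(\mathbf e,\mathbf e)_{L,[\phi]}+C_\lambda\int_0^t(1+b)\norm{\mathbf d}_{\HH^1}^2 .
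\]
For small $\lambda$ we arrive at $\norm{\mathbf d(t)}_{\HH^1}^2\le C\int_0^t(1+b)\norm{\mathbf d}_{\HH^1}^2$. Gronwall's lemma gives $\mathbf d=0$, and then $\mathbf e=0$ by \eqref{WF}.
\end{proof}

\end{document}
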